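\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\lc}{\operatorname{lc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Moduli of Local Connectivity]{Moduli of Local Connectivity for
Limit Sets of Kleinian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated Kleinian group with connected limit set
$\Lambda$. We estimate, from both sides and at all scales, the diameter needed
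for a continuum in $\Lambda$ to join two points at distance $\delta$. For pared
manifolds of bounded geometry it has order $\delta$, $\sqrt\delta$ or
$1/\log(1/\delta)$, except for singly degenerate closed surface groups, where it
lies between two powers of $\delta$. In arbitrary geometry we determine exactly
when it is bounded by a power of $\delta$. This gives an effective form, and a
new proof, of the local connectivity theorems of Mj.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main theorem of \cite{Mj1} says that a hyperbolic structure of bounded
geometry on a pared manifold with incompressible boundary admits a
Cannon-Thurston map and has locally connected limit set. Mj has since removed
the hypotheses \cite{Mj2,Mj3}, so that every connected limit set of a finitely
generated Kleinian group is known to be locally connected. Here we replace this
qualitative conclusion by a two-sided estimate.

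Throughout, $\Gamma$ is a non-elementary, torsion-free, finitely generated
Kleinian group with connected limit set $\Lambda$ and domain of discontinuity
$\Omega$. (Passing to a subgroup of finite index removes torsion and does not
change $\Lambda$.) The {\bf modulus of local connectivity} $\lc_K(\delta)$ of a
continuum $K\subset S^2$ is the least $\eta$ such that any two points of $K$ at
chordal distance at most $\delta$ lie in a subcontinuum of diameter at most
$\eta$. Thus $K$ is locally connected if and only if $\lc_K(\delta)\to0$ as
$\delta\to0$. We write $\lc$ for $\lc_\Lambda$.

An {\bf accidental axis} is a Poincar\'e geodesic in $\Omega$ invariant under a
parabolic element of $\Gamma$. The accidental axes cut $\Omega$ into
{\bf regions}, whose stabilizers we call the {\bf factors} of $\Gamma$. Each
factor is quasi-Fuchsian or singly degenerate, and there are finitely many up to
conjugacy. A degenerate factor $G$ acts both on $\HH$ and on its own domain of
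discontinuity $\Omega_G\cong\mathbb H^2$. Its {\bf distortion}, for base points
$o\in\HH$ and $z_0\in\Omega_G$, is
\[
\Delta_G(r)=2+\max\{d_{\Omega_G}(z_0,gz_0): g\in G,\ d(o,go)\le r\}.
\]
Let $\Delta$ be the maximum of $\Delta_G$ over representatives of the conjugacy
classes. Our main result is the following.

\medskip\noindent
{\bf Theorem \ref{main}:} {\it If $\Gamma$ has a degenerate factor, there is a
constant $C$ such that for all large $r$
\[
\lc\big(\Delta(r)^{-C}\big)\le r^Ce^{-r/4}
\qquad\text{and}\qquad
\lc\big(C\Delta(r)^{-1/2}\big)\ge C^{-1}e^{-r/2}.
\]
If it has none, then $\lc(\delta)\asymp\sqrt\delta$ when there is an accidental
axis, and $\lc(\delta)\asymp\delta$ otherwise.}
\medskip

The exponent $1/4$ is optimal. In the setting of \cite{Mj1} the answer is more
explicit. Bounded geometry means a positive lower bound on the lengths of closed
geodesics.

\medskip\noindent
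{\bf Theorem \ref{bounded}:} {\it Suppose that $\Gamma$ has bounded geometry and
has a degenerate factor. If $\Gamma$ is a closed surface group without
parabolics, then $C^{-1}\sqrt\delta\le\lc(\delta)\le C\delta^\theta$ for some
$\theta>0$. In every other case
\[
\lc(\delta)\asymp\frac1{\log(1/\delta)}.
\]}

Say that $\Lambda$ is {\bf H\"older connected} if $\lc(\delta)=O(\delta^\theta)$
for some $\theta>0$. This does not require bounded geometry. Regard an ending
lamination $\EE$ on a closed hyperbolic surface $X$ as a boundary point of the
curve graph. We say that $\EE$ has {\bf L\'evy type} if there are simple closed
curves $\beta_k$ whose Gromov product with $\EE$ is at least $k$ and whose
lengths satisfy $\log\ell_X(\beta_k)=O(k)$. This is the analogue of the condition
$\log q_k=O(k)$ on the denominators of a continued fraction.

\medskip\noindent
{\bf Theorem \ref{holder}:} {\it If $\Gamma$ has a degenerate factor, the
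following are equivalent.
\begin{enumerate}
\item $\Lambda$ is H\"older connected.
\item $\Delta$ grows at most exponentially.
\item $\Gamma$ is a singly degenerate closed surface group without parabolics,
and its ending lamination has L\'evy type.
\end{enumerate}}
\medskip

Almost every lamination has L\'evy type. At the other extreme, there are
punctured torus groups for which $\lc$ tends to zero more slowly than any
prescribed function (Section \ref{examples}). We do not determine the best
H\"older exponent of a degenerate group, beyond showing that it is at most
$1/2$.

Before Mj's work, local connectivity was proved for various degenerate groups by
Cannon and Thurston \cite{CT}, Minsky \cite{Mi1} and McMullen \cite{Mc2}, among
others. Anderson and Maskit \cite{AM} reduced the problem to the factors, and
Proposition \ref{reduction} is a quantitative form of their reduction. The
closest quantitative result is McMullen's theorem \cite{Mc1} that a simply
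connected component of $\Omega$ is a John domain only if it is a quasidisk. This
essentially identifies the case $\lc(\delta)\asymp\delta$. Miyachi \cite{Miy}
studied a different quantity, the modulus of continuity of the Cannon-Thurston
map, for degenerate groups of bounded geometry without parabolics. He showed that
this map is not H\"older, so H\"older connectivity cannot be read off from its
regularity.

Like \cite{Mj2}, we rely on the bi-Lipschitz model of Minsky and
Brock-Canary-Minsky \cite{Mi3,BCM}. We do not use the existence of
Cannon-Thurston maps.

\subsection{Closed Surface Groups of Bounded Geometry: A Sketch}

The simplest case shows the method. Let $\Gamma$ be a singly degenerate closed
surface group of bounded geometry, so that its end is swept out by equally spaced
surfaces. Let $q\in\Omega$ be at distance $\delta$ from $\Lambda$. Above $q$ there
is a point $m_0$ of the lifted base surface, at distance about $\log(1/\delta)$
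from $o$. Flow it out the end, obtaining points $m_1,m_2,\dots$ on successive
surfaces, with steps of bounded length. Up to additive constants,
\[
d(o,m_j)\ge\max\{\,j/C,\ \log(1/\delta)-Cj\,\}.
\]
So this {\it track} has Euclidean length $O(\delta^\theta)$ and converges to a
point $\Phi(q)\in\Lambda$. The map $\Phi$ is a retraction onto $\Lambda$. It takes
a segment of length $\delta$ joining two limit points to a continuum in $\Lambda$
of diameter $O(\delta^\theta)$ joining the same points.

The tracks are analogues of the flow lines of \cite{CT} and of the vertical rays
in the ladders of \cite{Mj1}. Controlling a set by a map that moves nearby points
only a little is the idea of Ahlfors' reflection argument \cite{Ah}.

Two difficulties arise in general. First, Margulis tubes and cusps are short
cuts, so a track may leave every ball very slowly. We show that the number of
blocks of the model within distance $R$ of the base point is at most about
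$e^{R/2}$. A step at distance $R$ has Euclidean size about $e^{-R}$, so tracks
still converge at a definite rate. Second, we must bound the hyperbolic length
that a track can cover while it is still near the base point in the quotient. We
show that this length is logarithmic in the distortion.

\subsection{Outline of the paper}

Section 2 collects facts from hyperbolic geometry and plane topology. Section 3
recalls the model and proves the two counting estimates just mentioned. Section 4
constructs the retraction for a degenerate factor. In Section 5 we assemble the
factors and prove the lower bounds. Section 6 treats cusps, H\"older connectivity
and bounded geometry, and gives examples.

\section{Preliminaries}

The letters $C$ and $c$ denote large and small positive constants. They depend
only on $\Gamma$ and on choices made once and for all, and may change from line
to line. Estimates for $\lc(\delta)$ are understood for small $\delta$. The
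theorems do not depend on the base points and are trivial if $\Omega=\emptyset$.
We therefore take $o$ outside the convex hull of $\Lambda$.

\subsection{Hyperbolic geometry}

For $y\in\HH$, let $|x-x'|_y$ be Euclidean distance in the closed ball model
centred at $y$. We omit the subscript when $y=o$. Writing $(x|x')_y$ for the
Gromov product, we have
\begin{equation}\label{visual}
|x-x'|_y\le Ce^{-(x|x')_y},\qquad |x-x'|_y\le e^{d(y,y')}|x-x'|_{y'}.
\end{equation}

The set of points moved at most $A$ by each of two non-commuting elements of
$\Gamma$ has diameter bounded in terms of $A$. Otherwise a limit of conjugates of
such pairs would have a common fixed point at infinity, whereas by the
J{\o}rgensen-Klein theorem it generates a non-elementary discrete group.

Take two points at distance $\rho$ from a geodesic, whose axial and angular
coordinates differ by $t$ and $\vartheta$. Their distance $d$ is given by
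\begin{equation}\label{cyl}
\sinh^2(d/2)=\cosh^2\rho\,\sinh^2(t/2)+\sinh^2\rho\,\sin^2(\vartheta/2).
\end{equation}
Hence, for two points on the boundary of a Margulis tube or of a cusp, the
distance $a$ along the boundary and the distance $d$ through the inside satisfy
\begin{equation}\label{shortcut}
1+a\asymp e^{d/2}.
\end{equation}

\begin{lemma}\label{helix}
Let $g$ be loxodromic with translation length $\ell$. Suppose that
$d(x,gx)\le A$ and $|k|\ell\le A$. Let $T$ be the set of points no farther from
the axis of $g$ than $x$ is. Then, with constants depending on $A$:
\begin{enumerate}
\item $d(x,g^kx)\le2\log(1+|k|)+C$;
\item if $y\notin T$ is at distance at least $s$ from $x$ and from $g^kx$, then
$|x-g^kx|_y\le Ce^{-(s+d(y,T))/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $g$ by $g^k$ multiplies the right side of \eqref{cyl} by at most
$Ck^2$. This gives (1). Let $x_0$ be the projection of $x$ to the axis and put
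$\rho=d(x,x_0)$. Both $x$ and $g^kx$ are within $\rho+A$ of $x_0$, while
$d(y,x_0)\ge\rho+d(y,T)$. So their Gromov products with $x_0$, based at $y$, are
at least $(s+d(y,T)-A)/2$. Now use \eqref{visual}.
\end{proof}

\subsection{Plane topology}

\begin{lemma}\label{gaps}
Let $F\subset S^2$ be closed and let $\sigma$ be an arc with end-points in $F$.
Suppose that the end-points of each component of $\sigma\setminus F$ lie in a
continuum in $F$ of diameter at most $\eta$. Then the end-points of $\sigma$ lie
in a continuum in $F$ of diameter at most $\diam\sigma+2\eta$.
\end{lemma}

\begin{proof}
Take the closure of the union of $\sigma\cap F$ and these continua. A separation
of this set would split $\sigma\cap F$ into two non-empty compact sets. Some
component of $\sigma\setminus F$ would then have an end-point in each, which is
impossible.
\end{proof}

Each component $D$ of $\Omega$ is simply connected. We use two facts about its
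Poincar\'e geodesics \cite[Chapter 4]{Po}. First, any sector of definite angle at
$z\in D$ contains a geodesic ray from $z$ of spherical length at most
$C\dist(z,\Lambda)$. Second, by the Gehring-Hayman theorem, the geodesic with the
same two prime ends as a crosscut $\sigma$ has diameter at most $C\diam\sigma$.
These spherical versions follow from the planar ones by rotating a distant point
of $\Lambda$ to $\infty$.

\begin{lemma}\label{neck}
\begin{enumerate}
\item Let $\xi$ be a direction at $z\in D$, and suppose that
$\dist(z,\Lambda)\le w$. Let $V$ be the union of the geodesic rays from $z$ making
an angle at most $\pi/8$ with $\xi$, and $H$ the union of those making an angle at
least $\pi/2$. Then
\[
\min\{\diam V,\diam H\}\le C\lc(Cw).
\]
\item Among any $n$ points of $D$ at mutual Poincar\'e distance at least $1$, more
than half are within $C/\sqrt n$ of $\Lambda$.
\end{enumerate}
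\end{lemma}

\begin{proof}
Choose a ray of length at most $Cw$ in each of the two sectors between $V$ and
$H$. Together with their end-points they form a crosscut $\sigma$, which separates
$V\setminus\{z\}$ from $H\setminus\{z\}$ in $D$. Join its end-points by a continuum
$K\subset\Lambda$ of diameter at most $\lc(Cw)$. The closed sets $\sigma\cup K$ and
$S^2\setminus D$ have connected intersection. By Janiszewski's theorem,
$\sigma\cup K$ separates $V\setminus\{z\}$ from $H\setminus\{z\}$ in $S^2$. Any round
disk containing $\sigma\cup K$ therefore contains $V$ or $H$. Since
$\lc(\delta)\ge\min\{\delta,\diam\Lambda\}$, this proves (1).

In (2), the round disks of radius $c\dist(z,\Lambda)$ about the given points $z$
are disjoint, so the sum of their areas is bounded.
\end{proof}

\subsection{Factors}

We use the following consequences of Ahlfors' finiteness theorem and Maskit's
structure theory \cite{Ma1,Ma2}. The accidental axes are disjoint and cover
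finitely many simple closed geodesics of $\Omega/\Gamma$. A region $\RR$ with
stabilizer $G$ satisfies $\overline\RR\cap\Lambda=\Lambda_G$, the limit set of $G$.
The group $G$ is the fundamental group of the finite type surface $\RR/G$, and its
parabolics are exactly the peripheral elements. Either $G$ is quasi-Fuchsian, or
it is singly degenerate and $\Omega_G=S^2\setminus\Lambda_G$ is a disk.

Finally, the M\"obius images $K$ of a fixed quasicircle satisfy
$\lc_K(\delta)\le C\delta$ with a single constant $C$ \cite{Ah}. This applies to the
limit sets of all the quasi-Fuchsian factors.

\section{The Model of a Degenerate Factor}

In this section and the next, $G$ is a fixed degenerate factor. Put $N=\HH/G$ and
$X=\Omega_G/G$. Let $S$ be a compact surface with interior $X$, let $\EE$ be the
ending lamination, and let $\mu$ be a shortest marking on $X$. Curves are simple,
closed and non-peripheral, and are realized as geodesics in $X$. Non-annular
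subsurfaces are realized as open sets with geodesic boundary. We write $d_Y$ for
subsurface projection distance, and $d_v$ when $Y$ is an annulus with core $v$.

\subsection{Definitions}

Fix a hierarchy from $\mu$ to $\EE$ and a resolution of it. The properties we need
are listed below. See \cite[Sections 4--6]{MM2} and \cite[Section 5]{Mi3}, and the
summary in \cite[Section 2]{BMM}.

\smallskip\noindent
{\bf (H1)} The hierarchy consists of geodesics $h$ in the curve complexes of
distinct subsurfaces $Y(h)$. The main geodesic has $Y(h)=S$ and is a ray converging
to $\EE$. The others have length within $C$ of $d_{Y(h)}(\mu,\EE)$. The resolution
is a sequence of slices. Ignoring annuli, a slice is a finite set of pairs
$(h,w)$, with $w$ a simplex of $h$. One pair belongs to the main geodesic. For
every other pair, $Y(h)$ is a component of $Y(h')\setminus w'$ for a pair $(h',w')$
of the same slice.

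\smallskip\noindent
{\bf (H2)} The simplices of a slice form a pants decomposition. Omitting
repetitions, we get a sequence $P_0,P_1,\dots$. Here $P_j$ arises from $P_{j-1}$ by
an elementary move, which replaces a curve $e_j^-$ by a curve $e_j^+$ inside a
one-holed torus or four-holed sphere $W_j$. The move traverses an edge of the
geodesic with domain $W_j$, and no edge is traversed twice. A curve that occurs,
called a {\bf hierarchy curve}, belongs to $P_j$ exactly for $j$ in a finite
interval.

\smallskip\noindent
{\bf (H3)} Let $\alpha'\in P_i$ and $\alpha\in P_j$, with $i\le j$. Whenever the
projections are defined,
\[
d_Y(\mu,\alpha')\le d_Y(\mu,\alpha)+C,\qquad d_Y(\mu,\alpha)\le d_Y(\mu,\EE)+C .
\]
If $\alpha'$ crosses $\alpha$, then $d_\alpha(\mu,\alpha')\le C$ and
$d_{\alpha'}(\alpha,\EE)\le C$.
\smallskip

The model of \cite[Sections 8, 9]{Mi3}, with the Bilipschitz Model Theorem and
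the Length Bound Theorem of \cite{BCM}, gives the following description of $N$.

\smallskip\noindent
{\bf (M1)} The convex core is covered by a locally finite family of {\bf blocks}
$B_0,B_1,\dots$ and {\bf tubes} $U(v)$, with disjoint interiors. There is one tube
for each hierarchy curve and each component of $\partial S$. All but finitely many
of the blocks and compact tubes lie in the core. The block $B_0$ is a compact
piece of the boundary block. For $j\ge1$, $B_j$ is $C$-bi-Lipschitz to one of two
standard blocks: $W_j\times[-1,1]$ with trenches along $e_j^-$ at the bottom and
$e_j^+$ at the top. Blocks are glued along pairs of pants. Each pair of pants of
the sequence $(P_j)$ is a top face of the block that creates it and a bottom face
of the block that destroys it.

\smallskip\noindent
{\bf (M2)} Each tube is a Margulis tube or a cusp, or else is $C$-bi-Lipschitz to
a fixed solid torus. The blocks meet $\partial U(v)$ in a chain of annuli, each
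$C$-bi-Lipschitz to a fixed annulus. Each side of $v$ determines a {\bf strand} of
this chain. The strand begins at the block that creates $v$ (or at $B_0$), runs in
increasing order through the $B_j$ for which $W_j$ is bounded by that side of $v$,
and ends at the block that destroys $v$. The two strands form a cycle. A component
of $\partial S$ has just one strand, which is infinite.

\smallskip\noindent
{\bf (M3)} Put $n_j=d_{e_j^-}(\mu,\EE)$. The length of $e_j^-$ in $N$ is at most
$C/(1+n_j)$.
\smallskip

Identify $(W_j,e_j^-,e_j^+)$ with one of two fixed compact hyperbolic surfaces with
geodesic boundary, each carrying a fixed pair of geodesics. We call this the
{\bf standard metric} on $W_j$. By (M1) there is a $C$-Lipschitz map
$f_j:W_j\to B_j$ in the correct homotopy class. Note also that, by (M2), a point
moved a bounded distance by an element representing $v$ is a bounded distance from
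the corresponding lift of $U(v)$.

\medskip\noindent
{\bf Summary of Notation:}
\begin{itemize}
\item $d_j$ and $u_j$ are the distances in $N$ from the image of $o$ to $B_j$ and
to $U(e_j^-)$. Thus $u_j\le d_j+C$.
\item The {\bf curves of $B_j$} are $e_j^\pm$ and the non-peripheral boundary
curves of $W_j$. The curves of $B_0$ are those of $P_0$.
\item $\|\alpha\|=\log(2+\ell_X(\alpha))$.
\item $L(r)$ is the maximum of $\|\alpha\|$ over the curves of blocks with
$d_j\le r$.
\end{itemize}

\subsection{Counting Blocks in a Ball}

A {\bf passage} is a walk along the chain of annuli of a single tube. If it takes
$a\ge1$ steps, its {\bf cost} is $\max\{c_0,\,2\log a-C_0\}$. The positive constants
$c_0$ and $C_0$ are fixed in the next proof.

\begin{lemma}\label{passages}
There is a sequence of passages from $B_0$ to $B_j$ of total cost at most $d_j+C$.
Any sequence of total cost at most $R$ has at most $CR$ passages and at most
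$Ce^{R/2}$ steps.
\end{lemma}

\begin{proof}
We may assume that $B_j$ lies in the convex core. Join $B_0$ to $B_j$ by a path in
the core of length at most $d_j+C$. Cut it into pieces, ending each piece at the
first point which lies in a block and comes at least a unit length after the start
of the piece.

A piece of length $\ell\ge1$ consists of a path of length at most $1$ between
points of blocks, possibly followed by a path in one tube. By (M2) and
\eqref{shortcut}, the first part can be replaced by a path of bounded length in the
union of the blocks. Adjacent blocks are consecutive on a strand, so this gives at
most $C_1$ passages of one step each. The second part gives one passage of at most
$C_1e^{\ell/2}$ steps. Take $c_0=1/(C_1+1)$ and $C_0=2\log C_1+1$. The piece then
costs at most $\ell$, and the first assertion follows.

A passage of cost $t$ has $t\ge c_0$, and so has at most $C(e^{t/2}-1)$ steps. This
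function of $t$ is superadditive, which gives the second assertion.
\end{proof}

The thick part of the core has polynomial growth in its own path metric
\cite{BCM}. We need an estimate for the metric of $N$, in which paths may cross
the tubes.

\begin{prop}\label{growth}
The number of $j$ with $d_j\le R$ is at most $C(1+R)^Ce^{R/2}$.
\end{prop}

\begin{proof}
Give different colours to the strands that begin at $B_0$. At the $j$th move, let
the two strands of $e_j^+$ inherit the colours of the two strands of $e_j^-$. An
index $i$ {\it shows} a colour if $B_i$ lies on a strand of that colour. The number
of colours is finite. Between two consecutive indices of a strand, no index shows
its colour.

Consider finite intervals $I$ of indices which are singletons or show at most $w$
colours. Let $V_w(R)$ be the largest number of indices that can be reached from
one index of such an $I$ by a sequence of passages of total cost at most $R$, all
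starting and ending in $I$. A passage may leave $I$ on the way. Clearly $V_0=1$. By
Lemma \ref{passages} it is enough to prove, by induction on $w$, that
\[
V_w(R)\le C(1+R)^{2w}e^{R/2}.
\]

Cut $I$, from left to right, into {\it epochs}. Each epoch is the shortest interval,
starting where the previous one stopped, that shows every colour shown by $I$. The
last epoch may be incomplete. Let $i<i'$ be consecutive on a strand, with at least
one of them in $I$. No complete epoch lies strictly between them. Hence:
\begin{itemize}
\item if both are in $I$, their epochs are equal or adjacent;
\item if only $i$ is in $I$, it lies in one of the last two epochs;
\item if only $i'$ is in $I$, it lies in the first epoch.
\end{itemize}
Arrange the epochs in a circle. Successive visits of a passage to $I$ are then at
most two epochs apart. By Lemma \ref{passages}, at most $Ce^{r/2}$ epochs can be
reached at cost at most $r$.

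Now split off the last index of every complete epoch. This divides $I$ into
{\it parts}, each of which is a singleton or shows at most $w-1$ colours. Sequences
whose passages all end in the initial part reach at most $V_{w-1}(R)$ indices. In
any other sequence, consider the last passage whose two ends lie in different
parts. Let $J$ be the part in which it starts. Let $r_1$ and $r_2$ be the integer
parts of the cost incurred before it and of its own cost.

There are at most $Ce^{r_1/2}$ choices for $J$. The tube of the passage meets blocks
with indices both inside and outside $J$. Its curve therefore belongs to
$\partial S$ or to one of the two pants decompositions at the ends of $J$, which
leaves at most $C$ choices. The annuli of this tube with indices in $J$ form at most
two subchains. The passage ends outside these subchains, within $Ce^{r_2/2}$ steps
of one of their ends. The remaining passages start and end in a single part.
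Therefore
\[
V_w(R)\le V_{w-1}(R)+C\sum_{r_1+r_2\le R}e^{(r_1+r_2)/2}\,V_{w-1}(R-r_1-r_2),
\]
and the induction is complete.
\end{proof}

\begin{cor}\label{tail}
For large $r$ we have $\sum_{j:\,d_j>r}e^{-(d_j+u_j)/2}\le r^Ce^{-r/2}$.
\end{cor}

\begin{proof}
A compact tube within distance $R$ of the base point meets a block within distance
$R+C$. Each block meets boundedly many tubes, and the curves $e_j^-$ are distinct.
So Proposition \ref{growth} also holds with $u_j$ in place of $d_j$. The terms with
$n\le u_j<n+1$ then contribute at most $C(1+n)^Ce^{-\max\{r,n\}/2}$. Sum over $n$.
\end{proof}

\subsection{Counting Moves that Meet a Curve}

Let $[t]_K$ equal $t$ if $t\ge K$, and $0$ otherwise. We use the formula of Choi and
Rafi \cite{CR}, as extended to curves by Watanabe \cite[Theorem 2.10]{Wa}. Since
$\ell_X(\alpha)$ is comparable to the intersection number of $\alpha$ with $\mu$, it
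says that for each sufficiently large $K$
\begin{equation}\label{CR}
\|\alpha\|\asymp1+\sum_{Y\text{ non-annular}}[d_Y(\mu,\alpha)]_K
+\sum_v\log^+[d_v(\mu,\alpha)]_K .
\end{equation}
The next lemma adapts the counting argument behind the distance formula of
\cite{MM2}.

\begin{lemma}\label{count}
Let $\alpha\in P_j$.
\begin{enumerate}
\item The number of $i\le j$ for which $\alpha$ meets $W_i$ is at most $C\|\alpha\|$.
\item The sum of $\log(2+n_i)$, over the $i\le j$ for which $e_i^-$ crosses $\alpha$,
is at most $C\|\alpha\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the non-annular geodesics $h$ which occur in the slices up to $P_j$ and for
which $\alpha$ meets $Y(h)$. Let $\nu(h)$ be the number of simplices of $h$ in those
slices. The number in (1) is at most $\sum\nu(h)$. By (H3),
$\nu(h)\le2d_{Y(h)}(\mu,\alpha)+C$.

Let $\Sigma_t$ be the sum of $\nu(h)$ over those $h$ whose domain has complexity $t$.
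Unless $h$ is the main geodesic, (H1) attaches it to a pair $(h',w')$, and $\alpha$
meets the larger domain $Y(h')$ as well. Boundedly many $h$ are attached to each
pair. So for any threshold $K'$,
\[
\Sigma_t\le CK'\Big(1+\sum_{t'>t}\Sigma_{t'}\Big)+\sum_h[\nu(h)]_{K'} .
\]
Fix $K'$ large. By \eqref{CR} the last sum is at most $C\|\alpha\|$. Downward
induction on $t$ proves (1).

In (2), the number of terms is bounded by (1), and $n_i\le d_{e_i^-}(\mu,\alpha)+C$
by (H3). The curves $e_i^-$ are distinct, so \eqref{CR} applies again.
\end{proof}

Every $W_i$ meets some curve of $P_j$. Hence
\begin{equation}\label{moves}
j\le C\max_{\alpha\in P_j}\|\alpha\| .
\end{equation}
Each curve of $P_j$ is a curve of a block $B_i$ with $i\le j$. Also $d_i\le C(i+1)$,
because each block after $B_0$ touches an earlier one. In the other direction, a
curve of $B_j$ is represented by an element $g$ with $d(o,go)\le2d_j+C$. So for large
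$r$,
\begin{equation}\label{LD}
cr\le L(r)\le\log\Delta_G(2r+C).
\end{equation}

\section{Construction of the Retraction}

\subsection{Tracks}

Choose two curves that fill $X$ and are not hierarchy curves. Let
$\GG\subset\Omega_G$ be the union of their lifts. Call $q\in\GG$ {\bf generic} if it
lies on only one of these lifts and on no lift of a hierarchy curve. Generic points
are dense in $\GG$. For such a point, let $\lambda$ be the lift containing it and
$\gamma$ the image of $\lambda$ in $X$.

Let $l$ and $l'$ be the first lifts of curves of $P_j$ that $\lambda$ meets on the two
sides of $q$. The arc between them projects to an essential simple arc in a pair of
pants. There are only finitely many classes of such arcs. So $l$ and $l'$ are at
distance at most $C$ in the standard metric of any $W_i$ for which this pair of pants
is a face of $B_i$. A lift of $f_i$ maps their common perpendicular to points which
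are moved at most $C$ by the generators of the stabilizers of both $l$ and $l'$.

Choose such a point, depending only on $\{l,l'\}$, and call it $m_j(q)$. By Section
2.1 it is well defined up to bounded error. The sequence $m_0(q),m_1(q),\dots$ is the
{\bf track} of $q$.

Call $j$ {\bf active} for $q$ if $q$ projects into $W_j$. If $j$ is not active, then
$m_j(q)=m_{j-1}(q)$. If it is active, both points project to within $C$ of $B_j$.
Infinitely many $j$ are active, since every pair of pants is eventually destroyed.

\begin{lemma}\label{step}
Let $j$ be active for $q$ and put $x=m_{j-1}(q)$. There are an element $g\in G$
representing $e_j^-$ and an integer $k$ such that
\[
d(x,gx)\le C,\qquad d(g^kx,m_j(q))\le C,\qquad |k|\le C(1+n_j).
\]
If $q$ also projects into a subsurface whose closure misses $e_j^-$, then $|k|\le C$.
\end{lemma}

\begin{proof}
We drop the subscript from $W_j$ and $e_j^\pm$, and work in the lift of $W$ that
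contains $q$. Truncate any cusps, and transfer the picture to the standard metric by
a homeomorphism respecting $e^\pm$. Until the last paragraph, distances in the
surface refer to this metric.

The graph $e^-\cup e^+$ cuts $W$ into annuli, one around each boundary component.
Call a point where $\lambda$ meets the lifted graph a {\it crossing}. Between two
consecutive crossings, $\lambda$ projects to a simple arc in one of the annuli, with
both ends on the same boundary circle. So consecutive crossings are within $C$ of
each other. Let $z$ be a crossing with no other crossing between it and $q$.

Let $l,l'$ be the lines defining $m_{j-1}(q)$. Let $\tau$ be their common
perpendicular and $I$ the closed arc of $\lambda$ between them, so that $z\in I$. The
lifts of $e^+$ meet the lifted pair of pants containing $I$ in disjoint segments of
length at most $C$. A segment met by $I$ ends on $l$, or ends on $l'$, or separates
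$l$ from $l'$. In the last case it meets $\tau$. If $z$ lies on such a segment, it is
within $C$ of $\tau$, and we put $k=0$ and let $g$ be any representative of $e^-$ that
moves $\tau$ a bounded distance.

Otherwise we may assume that $z$ lies on $l$ or on a segment ending on $l$. Then $l$
is a lift of $e^-$. Let $g$ generate its stabilizer. The segments ending on $l$ are the
first ones that $I$ meets, starting from $l$. Let $\kappa$ be the number of them met
after $z$. The last crossing of this kind ($z$ itself, if $\kappa=0$) is within $C$ of
$l$. It is also within $C$ of a separating segment or of $l'$. So it is within $C$ of
$\tau$. Thus $z$ is within $C$ of $l$ and within $C(1+\kappa)$ of $\tau$, and hence
\[
d(z,g^k\tau)\le C\quad\text{for some } |k|\le C(1+\kappa).
\]
The $\kappa$ segments lie on distinct lifts of $e^+$ which cross both $l$ and $\lambda$.
Counting intersections in the annular cover of $e^-$ gives
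$\kappa\le C(1+d_{e^-}(\gamma,e^+))$. The projections of $\gamma$ are uniformly close to
those of $\mu$, so $\kappa\le C(1+n_j)$ by (H3).

Repeat the argument with $e^-$ and $e^+$ exchanged. This time (H3) gives
$d_{e^+}(\gamma,e^-)\le C$. So $z$ is within $C$ of the common perpendicular that
defines $m_j(q)$. Applying the lift of $f_j$ proves the first assertion.

For the second assertion we return to the Poincar\'e metric, and bound $\kappa$. By
hypothesis, some lift of a boundary curve of the subsurface separates $q$ from $l$.
Let $\Pi$ be the half-plane which it bounds and which contains $q$. The translates
$g^n\Pi$ have disjoint boundary lines and are all at the same distance from $l$, so
they are disjoint, as are their arcs at infinity. Beyond $q$, the line $\lambda$ stays
in $\Pi$. Each of the $\kappa$ lifts of $e^+$ therefore crosses $l$ and has its end-point
on this side of $l$ in the arc at infinity of $\Pi$. No two of them can lie in the same
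$\langle g\rangle$-orbit. Since $e^+$ crosses $e^-$ at most twice, $\kappa\le2$.
\end{proof}

\subsection{The retraction $\Phi$}

To treat all conjugates of $G$ at once, we view $G$ from an arbitrary point of the
orbit $\Gamma o$.

\begin{lemma}\label{view}
If $y\in\Gamma o$, and $x$ is within $C$ of the convex hull of $\Lambda_G$, then
$d(y,x)\ge d(Go,x)-C$.
\end{lemma}

\begin{proof}
The point $y$ is outside the hull. Let $y'$ be the nearest point of the hull and put
$s=d(y,y')$. The boundary of the convex core of $N$ is a hyperbolic surface of finite
area. If $y'$ lies at depth $t$ in one of its cusps, then a parabolic moves $y'$ by at
most $Ce^{-t}$, and so moves $y$ by at most $Ce^{s-t}$. Non-trivial elements of $\Gamma$
move $y$ by at least $c$. Hence $t\le s+C$, and in all cases $d(y',Go)\le s+C$. By
convexity, $d(y,x)\ge s+d(y',x)-C\ge d(Go,x)-C$.
\end{proof}

\begin{prop}\label{retract}
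The limit $\Phi(q)=\lim m_j(q)$ exists for generic $q$, and extends to a continuous
retraction $\Phi:\GG\cup\Lambda_G\to\Lambda_G$. Let $y\in\Gamma o$, and let $q\in\GG$ be
within $\delta$ of $\Lambda_G$ in the metric $|\cdot|_y$. Then for all large $r$,
\begin{equation}\label{displace}
|\Phi(q)-q|_y\le e^{CL(r)}\delta+r^Ce^{-r/2}.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1: Convergence.} Let $j$ be active for $q$. By (M3), Lemma \ref{helix}
applies to the data of Lemma \ref{step}. Every point of $T$ is moved at most $C$ by
$g$, so $T$ is within $C$ of a lift of $U(e_j^-)$. By Lemma \ref{view}, we have
$d(y,T)\ge u_j-C$, and we may take $s=d_j-C$. Thus
\begin{align}
d(m_{j-1}(q),m_j(q))&\le2\log(2+n_j)+C,\label{hypstep}\\
|m_{j-1}(q)-m_j(q)|_y&\le Ce^{-(d_j+u_j)/2}.\label{eucstep}
\end{align}
(The condition $y\notin T$ can fail only for the finitely many $j$ with $u_j\le C$, and
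for these \eqref{eucstep} is trivial.) By Corollary \ref{tail}, the tracks converge
uniformly in $q$. They stay near the hull and leave every compact set, so their
limits lie in $\Lambda_G$.

\smallskip\noindent
{\bf Step 2: Continuity on $\GG$.} Fix $q_0\in\GG$ and $j$. Let $q,q'$ be generic points
sufficiently close to $q_0$, and compare the pairs of lines that define $m_j(q)$ and
$m_j(q')$. Either the pairs have a line in common, or they bound the same lifted pair
of pants and are linked. In the first case both points are within $C$ of one lift of
a tube $U(v)$ with $v\in P_j$. In the second case the common perpendiculars cross, so
the two points are within $C$ of each other.

As $j\to\infty$, the tubes and pairs of pants of $P_j$ leave every compact subset of
$N$. Lifted tubes are uniformly quasiconvex. So $|m_j(q)-m_j(q')|\le\epsilon_j$, where
$\epsilon_j\to0$. With Step 1, this shows that the oscillation of $\Phi$ at $q_0$ is zero.
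Hence $\Phi$ extends continuously to $\GG$, and it suffices to prove \eqref{displace}
for generic $q$.

\smallskip\noindent
{\bf Step 3: The start of the track.} Write $q=gq_0$, with $g\in G$ and $q_0$ in a fixed
compact subset of $\GG$. Then $d(m_0(q),go)\le C$. Choose $\zeta\in\Lambda_G$ with
$|q-\zeta|_y\le\delta$. The point $q_0$ is a definite distance from $\Lambda_G$, so the
geodesic $(q,\zeta)$ passes within $C$ of $go$. This geodesic lies within
$|\cdot|_y$-distance $\delta$ of $q$. Consequently
\begin{equation}\label{start}
|x-q|_y\le Ce^{d(x,m_0(q))}\,\delta\qquad\text{for all }x\in\HH.
\end{equation}

\smallskip\noindent
{\bf Step 4: The estimate.} Let $j$ be the last active index with $d_j\le r$, or $0$ if
there is none. By \eqref{eucstep} and Corollary \ref{tail},
$|\Phi(q)-m_j(q)|_y\le r^Ce^{-r/2}$. In view of \eqref{start}, it remains to show that
$d(m_0(q),m_j(q))\le CL(r)$. We may assume $j\ge1$.

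Let $\mathcal A\subset P_j$ consist of $e_j^+$ and the non-peripheral boundary curves of
$W_j$. It has at most five elements, and each satisfies $\|\alpha\|\le L(r)$. Let
$i\le j$ be active. Both $W_i$ and $W_j$ contain the image of $q$. So either $W_i$ meets
a boundary curve of $W_j$, or $W_i=W_j$. In both cases $W_i$ meets a curve of
$\mathcal A$. By Lemma \ref{count}(1), there are at most $CL(r)$ such indices.

The steps for which $e_i^-$ crosses a curve of $\mathcal A$ have total length at most
$CL(r)$, by \eqref{hypstep} and Lemma \ref{count}(2). For any other step, note that
$e_i^-\notin P_j$ by (H2), and that $e_j^+$ cuts $W_j$ into pairs of pants. So $e_i^-$
misses the closure of $W_j$. By the last part of Lemma \ref{step}, such a step has
length at most $C$. This proves \eqref{displace}.

Finally, \eqref{displace} shows that $|\Phi(q)-q|\to0$ as $q$ approaches $\Lambda_G$. So
$\Phi$ extends continuously by the identity on $\Lambda_G$.
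\end{proof}

\begin{cor}\label{factor}
For every conjugate $G'$ of $G$ in $\Gamma$, and all large $r$,
\[
\lc_{\Lambda_{G'}}(\delta)\le e^{CL(r)}\delta+r^Ce^{-r/2}.
\]
\end{cor}

\begin{proof}
It is equivalent to prove the estimate for $\Lambda_G$ in each metric $|\cdot|_y$, with
$y\in\Gamma o$. Put $F=\GG\cup\Lambda_G$. There are finitely many $G$-orbits of components
of $S^2\setminus F$. A component is either a relatively compact polygon in $\Omega_G$,
or covers a once-punctured polygon in $X$. In the second case, once the parabolic is
normalized to $z\mapsto z+1$, it is bounded by a periodic piecewise smooth curve with
non-zero angles. In both cases its boundary is a quasicircle.

Let $a,b\in\Lambda_G$ with $|a-b|_y\le\delta$. Apply Lemma \ref{gaps} to the spherical
segment between them. We obtain a continuum $K\subset F$ containing $a$ and $b$, of
diameter at most $C\delta$. Then $\Phi(K)\subset\Lambda_G$ is a continuum containing $a$
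and $b$, and \eqref{displace} bounds its diameter.
\end{proof}

\section{Proof of Main Theorem}

\subsection{From the Factors to the Group}

\begin{prop}\label{reduction}
With the supremum taken over all factors $G$,
\[
\lc(\delta)\le C\sqrt\delta+C\sup_G\lc_{\Lambda_G}(C\sqrt\delta).
\]
If there are no accidental axes, then
$\lc(\delta)\le\delta+2\sup_G\lc_{\Lambda_G}(\delta)$.
\end{prop}

\begin{proof}
By Lemma \ref{gaps}, applied to a spherical segment, it suffices to join the two
end-points $a\ne b$ of a crosscut of a component $D$ of $\Omega$, when the crosscut has
diameter at most $\delta$. If there are no accidental axes, $\partial D$ is the limit
set of a factor, and the second assertion follows.

In general, let $\sigma$ be the Poincar\'e geodesic with the same prime ends as the
crosscut. It has diameter at most $C\delta$. Suppose that it crosses an accidental axis
at $z$. Let $p$ generate the stabilizer of the axis, and let $\zeta$ be the fixed point
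of $p$. Then $d_D(z,pz)\le C$, so $|z-pz|\le C\delta$ by Koebe's theorem. On the other
hand, every parabolic satisfies
\[
|z-pz|=\sinh\big(\tfrac12d(o,po)\big)\,|z-\zeta|\,|pz-\zeta| ,
\]
as one sees by rotating $\zeta$ to $\infty$. Since $d(o,po)\ge c$, we get
$|z-\zeta|\le C\sqrt\delta$.

List the fixed points $\zeta_i$ of the axes that $\sigma$ crosses, in order. All are
within $C\sqrt\delta$ of $a$. Two consecutive ones lie in the limit set of the factor
stabilizing the region between their axes. If the list has a last term, then that
term and $b$ also lie in the limit set of one factor. If it has none, the crossing
points tend to $b$, and the same estimate, with $\dist(z,\Lambda)$ in place of $\delta$,
gives $\zeta_i\to b$. The same holds at $a$. If the list is empty, $a$ and $b$ lie in the
limit set of one factor.

Join each consecutive pair by a continuum of least diameter in the limit set of its
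factor. The closure of the union is a continuum of the required size containing $a$
and $b$.
\end{proof}

From now on, $L(r)$ denotes the maximum over representatives of the conjugacy classes
of degenerate factors. If there is such a factor, Proposition \ref{reduction} and
Corollary \ref{factor} give, for all large $r$,
\begin{equation}\label{upper}
\lc(\delta)\le e^{CL(r)}\sqrt\delta+r^Ce^{-r/2}.
\end{equation}

\subsection{The Two-Sided Estimate}

\begin{theorem}\label{main}
If $\Gamma$ has a degenerate factor, there is a constant $C$ such that for all large $r$
\[
\lc\big(\Delta(r)^{-C}\big)\le r^Ce^{-r/4}
\qquad\text{and}\qquad
\lc\big(C\Delta(r)^{-1/2}\big)\ge C^{-1}e^{-r/2}.
\]
If it has none, then $\lc(\delta)\asymp\sqrt\delta$ when there is an accidental axis, and
$\lc(\delta)\asymp\delta$ otherwise.
\end{theorem}

\begin{proof}
{\it Upper bound.} By \eqref{LD}, there is a constant $C'$ such that the first term of
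\eqref{upper} is at most $e^{-r}$ when $\delta=\Delta(2r+C)^{-C'}$. Now rename $2r+C$ as
$r$.

\smallskip\noindent
{\it Lower bound.} Choose a factor $G$ and an element $g\in G$ realizing $\Delta(r)$. We
may take $z_0$ in the region of $G$, which lies in a component $D$ of $\Omega$. Since
$D\subset\Omega_G$, the geodesic of $D$ from $z_0$ to $gz_0$ has length at least
$\Delta(r)-2$.

The element $g$ preserves $\Lambda$ and is an isometry from $|\cdot|_o$ to $|\cdot|_{go}$.
So Lemma \ref{neck} holds in both metrics. By its second part, there is a point $z$ in
the middle third of the geodesic which is within $w=C\Delta(r)^{-1/2}$ of $\Lambda$ in
both metrics. Put $\eta=\lc(Cw)$. We may assume that $\eta$ is small.

The perpendicular at $z$ divides $D$ into closed half-planes $H^-\ni z_0$ and
$H^+\ni gz_0$. Apply Lemma \ref{neck}(1) to the direction pointing to $z_0$. The sector
$V$ contains the Poincar\'e disk of radius $1$ about $z_0$, so it has definite diameter.
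Hence $H^+$ has diameter at most $C\eta$ in $|\cdot|_o$. By symmetry, $H^-$ has diameter at
most $C\eta$ in $|\cdot|_{go}$.

Let $x$ be the midpoint of $[o,go]$. By \eqref{visual}, $D=H^-\cup H^+$ has diameter at
most $Ce^{r/2}\eta$ in $|\cdot|_x$. But $x$ is within $C$ of the convex hull of
$\Lambda_G\subset\partial D$, so this diameter is at least $c$. Thus $\eta\ge ce^{-r/2}$.

\smallskip\noindent
{\it No degenerate factor.} The limit sets of the factors are then uniform quasicircles,
and the upper bounds follow from Proposition \ref{reduction}. Always
$\lc(\delta)\ge\delta$. If there is an accidental axis, normalize its parabolic to be
$z\mapsto z+1$, and fix $z_1$ on the axis. The point $z_1+n$ is within $Cn^{-2}$ of
$\Lambda$. It divides the axis into two rays, each of diameter at least $c/n$. Lemma
\ref{neck}(1) gives $\lc(Cn^{-2})\ge c/n$.
\end{proof}

\section{Examples and Consequences}

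\subsection{Degenerate Factors with Cusps}

\begin{prop}\label{cusps}
If some degenerate factor contains a parabolic, then
$\lc(\delta)\ge c/\log(1/\delta)$.
\end{prop}

\begin{proof}
Let $G$ be the factor and $\RR\subset D$ its region. Add to $\RR$ its boundary axes, and
remove small horodisks at the cusps. The result is the universal cover of a compact
surface $\Sigma$ with fundamental group $G$. Fix a boundary component $b$ of $\Sigma$ and
a lift $\tilde b$. Normalize so that the stabilizer of $\tilde b$ is generated by
$p(z)=z+1$. By Shimizu's lemma, the lower left entry of every element of
$G\setminus\langle p\rangle$ has modulus at least $1$.

By an {\it arc} we mean an oriented essential simple arc in $\Sigma$ with both ends on
$b$. A lift of an arc $a$ that starts on $\tilde b$ ends on some $g\tilde b$. Define its
{\it height} by $\hgt(a)=\operatorname{Im}g(\infty)$. Fix an arc $a_0$.

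\smallskip\noindent
{\bf Step 1:} {\it Disjoint arcs have heights within $C$ of each other.} Extend them to an
ideal triangulation, and realize it by a pleated surface in $\HH/G$. The inscribed disk
of each triangle embeds in this surface. So its centre lies in the thick part, and
carries two non-commuting loops of bounded length. In a lifted triangle
$(\infty,\zeta,\zeta')$, the centre is therefore moved at most $C$ by an element outside
$\langle p\rangle$. By Shimizu's lemma its Euclidean height is bounded. Hence so is the
Euclidean distance from $\zeta$ to $\zeta'$. Modulo $p$, there are boundedly many triangles
at $\infty$, and the claim follows.

\smallskip\noindent
{\bf Step 2:} {\it $|\hgt(a)|\le C\log(2+i(a,a_0))$.} Put the arcs in minimal position.
Follow $a$ until it first meets $a_0$, and then follow the half of $a_0$ that meets $a$
less often. The resulting arc can be made disjoint from $a_0$, and meets $a$ at most half
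as often as $a_0$ does. Repeat with this arc in place of $a_0$, and use Step 1.

\smallskip\noindent
{\bf Step 3:} {\it Heights are unbounded.} A block meeting the cusp $U(b)$ has a pair of
pants adjacent to $b$ as a face. This contains an arc for which $p$ and $gpg^{-1}$ both
move some point $x$ over the block by at most $C$. By Shimizu's lemma, $x$ is within $C$
of the point $(g(\infty),1)$ of the upper half-space. These blocks leave every compact
set, so the heights are unbounded.

\smallskip\noindent
{\bf Step 4:} Let $n$ be large, and choose an arc $a$ with $|\hgt(a)|$ much larger than
$\log n$. Realize $a$ and $a_0$ as geodesics orthogonal to $b$, in the metric induced from
$D$. Travelling along $a$, call a point of $a\cap a_0$ a {\it record} if it is closer along
$a_0$ to the terminal point of $a_0$ than all earlier ones. Following $a$ up to a record,
and then $a_0$ to its end, gives an arc. These arcs form a unicorn path from $a_0$ to $a$,
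in which consecutive arcs have disjoint representatives \cite[Section 3]{HPW}.

A record within distance $n$ of the start of $a$ gives an arc meeting $a_0$ at most $Cn$
times. Its height is $O(\log n)$ by Step 2. By Step 1 there must be a record beyond
distance $n$, and the arc of the first such record also has height $O(\log n)$.

Let $\tilde a$ be a lift of $a$ starting on $\tilde b$, and $z_1\in\tilde a$ the lift of
this record. Then $z_1\in g\tilde a_0$, where $\tilde a_0$ is a fixed lift of $a_0$ ending on
$\tilde b$, and $|\operatorname{Im}g(\infty)|\le C\log n$. The set
$\tilde a_0\cup\tilde b$ is at positive Euclidean distance from
$\Lambda_G\cap\mathbb C$, which contains the pole of $g$. By Shimizu's lemma, its image
under $g$ is at bounded Euclidean distance from $g(\infty)$. After translating
$\tilde a$ by a power of $p$, the complex number $z_1$ therefore has modulus at most
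$C\log n$. For the same reason, the terminal point of $\tilde a$ has modulus at least
$|\hgt(a)|-C$. So the part of $\tilde a$ beyond distance $n$ has chordal diameter at
least $c/\log n$.

By Lemma \ref{neck}(2), some point of $\tilde a$ at distance between $n/2$ and $n$ from
its start is within $C/\sqrt n$ of $\Lambda$. Apply Lemma \ref{neck}(1) at this point,
with the direction pointing backwards. Then $V$ contains $\tilde b$, and $H$ contains the
part of $\tilde a$ just considered. Hence $\lc(C/\sqrt n)\ge c/\log n$.
\end{proof}

Suppose instead that a degenerate factor $G$ has no parabolics. Its region is then a
whole component $D$ of $\Omega$, with $\partial D=\Lambda_G$. So
$D=\Omega_G\supset\Omega$, and $\Gamma=G$ is a closed surface group.

\subsection{H\"older Connectivity}

\begin{theorem}\label{holder}
If $\Gamma$ has a degenerate factor, the following are equivalent.
\begin{enumerate}
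\item $\Lambda$ is H\"older connected.
\item $\Delta$ grows at most exponentially.
\item $\Gamma$ is a singly degenerate closed surface group without parabolics, and its
ending lamination has L\'evy type.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{main} shows that (1) and (2) are equivalent.

Assume (3). Let $\alpha$ be a curve of a block with $d_j\le r$. Since $S$ is closed, a
passage moves a bounded distance in the curve graph. So $d_S(\mu,\alpha)\le Cr$ by Lemma
\ref{passages}. Take $\beta_k$ as in the definition of L\'evy type, with $k$ a large fixed
multiple of $r$.

Let $Y$ be a proper subsurface for which $d_Y(\mu,\alpha)$ is large. By the bounded
geodesic image theorem \cite[Theorem 3.1]{MM2}, $\partial Y$ is within $Cr$ of $\mu$ in the
curve graph. It is therefore far from geodesics joining $\beta_k$ to $\EE$, and the same
theorem gives $d_Y(\beta_k,\EE)\le C$. By (H3),
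\[
d_Y(\mu,\alpha)\le d_Y(\mu,\beta_k)+C .
\]
This also holds for $Y=S$. Applying \eqref{CR} with two thresholds gives
$\|\alpha\|\le C\|\beta_k\|\le Cr$. So $L(r)\le Cr$, and (1) follows from \eqref{upper}.

Conversely, assume (1) and (2). By Proposition \ref{cusps} and the remark after it,
$\Gamma$ is a singly degenerate closed surface group without parabolics. By \eqref{LD},
$L(r)\le Cr$ for large $r$. Choose a curve $v_i$ from each simplex of the main geodesic.
Fix $j$, and let $k$ be the last index for which $v_k$ occurs in $P_0,\dots,P_j$.

Let $\nu_i$ be the number of $j'\le j$ such that $P_{j'}$ contains a curve equal to or
disjoint from $v_i$. Each $P_{j'}$ contains a simplex of the main geodesic, so it is
counted at most five times. Thus $\sum\nu_i\le5(j+1)$.

Suppose that $j'\le j$ and $v_i\in P_{j'}$. The tube of each curve of $P_{j'}$ meets
$B_0,\dots,B_j$ in a subchain of at most $C(1+\nu_i)$ annuli. By \eqref{shortcut}, this
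subchain has diameter at most $C\log(2+\nu_i)$ in $N$. So the pairs of pants of all these
$P_{j'}$, viewed as faces of blocks, lie in a set of diameter at most $C\log(2+\nu_i)$. The
sets for $i$ and $i+1$ overlap, because the pants decomposition does not change when the
main geodesic advances. By concavity of the logarithm,
\[
\max_{j'\le j}d_{j'}\le C\sum_{i\le k}\log(2+\nu_i)
\le C(k+1)\log\Big(2+\frac{5(j+1)}{k+1}\Big).
\]
By \eqref{moves} and the linear bound on $L$, the index $j$ is at most a constant times
the right side. This forces $j\le C(k+1)$. The right side is then $O(k)$, and so
$\|v_i\|=O(k)$ for all $i\le k$. As $j$ varies, $k$ increases to infinity by bounded jumps.
Hence $\|v_i\|=O(i)$, and $\EE$ has L\'evy type.
\end{proof}

\subsection{Bounded Geometry}

The next theorem, with the last sentence of Theorem \ref{main}, covers all the pared
manifolds of \cite{Mj1}. Their conformal boundary is incompressible, so their limit sets
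are connected.

\begin{theorem}\label{bounded}
Suppose that $\Gamma$ has bounded geometry and has a degenerate factor. If $\Gamma$ is a
closed surface group without parabolics, then
$c\sqrt\delta\le\lc(\delta)\le C\delta^\theta$ for some $\theta>0$. In every other case
$\lc(\delta)\asymp1/\log(1/\delta)$.
\end{theorem}

\begin{proof}
For each degenerate factor, Minsky's theorem \cite{Mi2} bounds $d_Y(\mu,\EE)$ over all
proper subsurfaces $Y$, including annuli.

In the closed case, (H3) and \eqref{CR} then give $\|v_k\|=O(k)$ along the main geodesic.
So Theorem \ref{holder} gives the upper bound.

For the lower bound we use deep points, as in \cite{Mc1}. This argument does not need
bounded geometry. The boundary of the convex core is compact. So for large $t$ there is a
point $x$ of the hull, at distance $t$ from its boundary, with $d(o,x)\le t+C$. The set
$\Lambda$ is $Ce^{-t}$-dense in the metric $|\cdot|_x$. Hence there is a round disk, of
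chordal radius comparable to $e^{-t}$, all of whose points are within $Ce^{-2t}$ of
$\Lambda$. Since $\Omega$ is dense, some Poincar\'e geodesic segment joins $z_0$ to a point
very near the centre of this disk. Apply Lemma \ref{neck}(1) at a point where the segment
crosses the concentric circle of half the radius. This gives $\lc(Ce^{-2t})\ge ce^{-t}$.

In every other case, all degenerate factors have cusps, and Proposition \ref{cusps} gives
the lower bound. Fix such a factor. By (H1), all geodesics except the main one have
bounded length. So boundedly many moves take place at each simplex of the main geodesic.
A curve is disjoint from at most three of these simplices. Hence each pair of pants
survives for boundedly many moves, and consecutive indices on a strand differ by at most
$C$. Lemma \ref{passages} now gives
\begin{equation}\label{depth}
j\le Ce^{d_j/2}.
\end{equation}
The $n_j$ are bounded, so all steps of a track have bounded length. By Lemma \ref{view}
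and \eqref{depth}, the $j$th step has $|\cdot|_y$-length at most $Ce^{-d_j}\le Cj^{-2}$.
Using \eqref{start} for the first $k$ steps, we may replace \eqref{displace} by
\[
|\Phi(q)-q|_y\le e^{Ck}\delta+C/k\qquad(k\ge1).
\]
The proofs of Corollary \ref{factor} and of \eqref{upper} then give
$\lc(\delta)\le e^{Ck}\sqrt\delta+C/k$. Take $k$ to be a small multiple of $\log(1/\delta)$.
\end{proof}

\subsection{Examples}\label{examples}

\noindent{\bf The exponent $1/4$ is optimal.} Let $\Gamma$ be a singly degenerate punctured
surface group of bounded geometry, with no accidental parabolics. A geodesic loop of
length $r$ at the base point stays within distance $r/2$ of it. By \eqref{depth}, it meets
only blocks of index at most $Ce^{r/4}$. Pushing it out of the cusps gives a loop of length
at most $Ce^{r/2}$, by \eqref{shortcut}. The compact tubes have bounded geometry, so this
loop can be pushed down to $B_0$ one block at a time, each time multiplying its length by
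at most $C$. Hence $\log\Delta(r)\le Ce^{r/4}$. By Proposition \ref{cusps},
$\lc(\Delta(r)^{-A})\ge cA^{-1}e^{-r/4}$ for every $A\ge1$.

\medskip\noindent
{\bf Almost every lamination has L\'evy type.} Let $S$ be closed. Consider a Teichm\"uller
ray whose vertical lamination $\EE$ is minimal and filling, and let $s_t$ be a shortest
curve at time $t$. Then $\log\ell_X(s_t)=O(t)$. The path $t\mapsto s_t$ is a uniform
unparametrized quasigeodesic in the curve graph \cite{MM1}, and it converges to $\EE$
\cite{Kl}. So there is a constant $A=A(S)$ such that
\[
d_S(s_0,s_{nT})\ge\sum_{i<n}\big(d_S(s_{iT},s_{(i+1)T})-A\big).
\]
For large $T$, the mean of $d_S(s_0,s_T)$ with respect to the Masur-Veech measure exceeds
$A$. The Teichm\"uller flow is ergodic \cite{Mas}. Averaging the inequality over starting
times in $[0,T]$ and applying the ergodic theorem, we find that $d_S(s_0,s_t)$ grows at
least linearly along almost every ray. Thus almost every $\EE$, for Thurston's measure,
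has L\'evy type. The corresponding singly degenerate groups have H\"older connected limit
sets.

\medskip\noindent
{\bf There is no universal modulus.} Let $\psi$ be a positive increasing function with
$\psi(\delta)\to0$ as $\delta\to0$. Choose an irrational slope whose continued fraction
coefficients tend to infinity, so fast that the denominators satisfy
$\psi(jq_j^{-1/2})\le e^{-j^2}$. Take a singly degenerate punctured torus group with this
ending lamination. Up to a shift of index, $P_j$ is eventually the $j$th convergent, which
has length at least $cq_j$ on $X$. Since $d_j\le Cj$, we have $\Delta(Cj)\ge cq_j$. Theorem
\ref{main} gives $\lc(jq_j^{-1/2})\ge e^{-Cj}$ for large $j$. Hence
$\limsup_{\delta\to0}\lc(\delta)/\psi(\delta)=\infty$.

\end{document}
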